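\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}\setlist{nosep}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{\mathsf{d}}
\DeclareMathOperator{\Dist}{\mathsf{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\newcommand*{\R}{\mathbf R}
\newcommand*{\Z}{\mathbf Z}
\newcommand*{\A}{\mathcal A}
\newcommand*{\Nb}{\mathcal N}
\newcommand*{\X}{X_{\Dist}}
\newcommand{\eps}{\varepsilon}

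\title{Quasitree models for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every group acting properly on a CAT(0) space acts on a quasitree with all of its contracting elements loxodromic and WPD. The quasitree is obtained by collapsing the curtain model of Petyt--Spriano--Zalloum. The same construction turns any acylindrical action on a hyperbolic space into an acylindrical action on a quasitree with the same loxodromic elements. Finally, we show that WPD cannot be upgraded to acylindricity: there is a compact nonpositively curved square complex whose fundamental group has no universal acylindrical action on any hyperbolic space. This group is cocompactly cubulated but not hierarchically hyperbolic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

There are two standard ways of turning rank-one isometries of a CAT(0) space into loxodromic isometries of a hyperbolic space. The projection complexes of Bestvina--Bromberg--Fujiwara \cite{BBF,BBFS} are quasitrees, but they are built from finitely many conjugacy classes at a time. The \emph{curtain model} $\X$ of a CAT(0) space $X$, due to Petyt--Spriano--Zalloum \cite{PSZ}, handles all of them together: if $G$ acts properly on $X$, then every contracting element of $G$ is a WPD loxodromic of the hyperbolic space $\X$. In general, though, $\X$ is far from being a tree. For example, the curtain model of $\mathbf H^2$ is quasiisometric to $\mathbf H^2$.

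The results of \cite{PSZ} have been extended to arbitrary geodesic spaces by Zbinden \cite{Zbinden} and Petyt--Zalloum \cite{PZ}, and to spaces with path systems by Dru\c{t}u--Spriano--Zbinden \cite{DSZ}. These works weaken the hypotheses, and their output is again a hyperbolic space with a WPD or non-uniformly acylindrical action. This paper is about the conclusion. We show that the hyperbolic space can always be taken to be a quasitree, and that the action cannot always be taken to be acylindrical.

Call a connected graph a \emph{$\Delta$--quasitree} if every edge path joining the endpoints of a geodesic comes within distance $\Delta$ of each vertex of that geodesic. By Manning's bottleneck criterion \cite[Thm~4.6]{Manning}, such a graph is quasiisometric to a tree, with constants depending only on $\Delta$. All actions are by isometries, and ``proper'' means metrically proper.

\begin{introthm}\label{ithm:cat0}
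Let $G$ be a group acting properly on a CAT(0) space $X$. There is an action of $G$ on a $6$--quasitree $Q$, and an equivariant coarsely Lipschitz map $X\to Q$, such that the following hold.
\begin{itemize}
\item A semisimple element of $G$ is contracting if and only if it is loxodromic on $Q$.
\item The action on $Q$ is non-uniformly acylindrical. In particular, every contracting element of $G$ is WPD on $Q$.
\item CAT(0) geodesics map to unparametrised rough geodesics of $Q$, with a constant that is independent of $X$ and $G$.
\end{itemize}
\end{introthm}

\noindent Recall that, in proper CAT(0) spaces, contracting isometries are the same as rank-one isometries \cite{BF09}. To our knowledge Theorem~\ref{ithm:cat0} is new even for cocompactly cubulated groups: the contact graph is a quasitree \cite{Hagen}, but rank-one elements can act on it elliptically. One cannot replace the quasitree by a tree, nor drop properness; see Remark~\ref{rem:sharp}.

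\subsection{Other hyperbolic actions}

The CAT(0) hypothesis is only used to provide the curtain model. What we actually prove is a statement about arbitrary actions on hyperbolic spaces.

\begin{introthm}\label{ithm:general}
Let $G$ be a group acting on a geodesic hyperbolic space $Z$. In each of the following cases there is an action of $G$ on a $6$--quasitree $Q$, and an equivariant coarsely Lipschitz map $Z\to Q$, with the stated properties.
\begin{enumerate}
\item If $G$ is countable, then every WPD loxodromic of $Z$ is a WPD loxodromic of $Q$. If, in addition, the action on $Z$ is non-uniformly acylindrical, then so is the action on $Q$.
\item If the action on $Z$ is acylindrical, then the action on $Q$ is acylindrical and has exactly the same loxodromic elements.
\end{enumerate}
\end{introthm}

The first item also applies to the hyperbolic spaces constructed in \cite{Zbinden,PZ,DSZ}. The second strengthens Balasubramanya's theorem that acylindrically hyperbolic groups have non-elementary acylindrical actions on quasitrees \cite{Bal}; the new point is that no loxodromic element is lost.

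Following Osin \cite{Osin}, an element of $G$ is a \emph{generalised loxodromic} if it is loxodromic in some acylindrical action on a hyperbolic space, and such an action is \emph{universal} if all generalised loxodromics are loxodromic in it. By Theorem~\ref{ithm:general}, a group that has a universal acylindrical action has one on a quasitree. Applying the theorem to Cayley graphs of hyperbolic groups and to the actions studied in \cite{MM,Bowditch}, \cite{ABD,CCT}, and \cite{BFe}, respectively, gives the following.

\begin{introcor}\label{icor:examples}
\leavevmode
\begin{itemize}
\item Every hyperbolic group acts acylindrically on a quasitree with all elements of infinite order loxodromic.
\item The mapping class group of a closed orientable surface of genus at least two acts acylindrically on a quasitree whose loxodromics are exactly the pseudo-Anosovs.
\item Hierarchically hyperbolic groups and finite-rank Coxeter groups have universal acylindrical actions on quasitrees.
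\item For $n\ge3$, the group $\Out F_n$ acts on a quasitree with every fully irreducible element loxodromic and WPD.
\end{itemize}
\end{introcor}

\subsection{Acylindricity}

The strongest statement one could hope for is Theorem~\ref{ithm:cat0} with a genuinely acylindrical action, at least when $G$ acts geometrically. It is asked in \cite[\S1]{PSZ} whether non-uniform acylindricity is optimal, and suggested there that a variant of a group of Shepherd \cite{Shepherd} fails to act acylindrically on its curtain model. We confirm this, and show that no other choice of hyperbolic space can do better.

\begin{introthm}\label{ithm:no_universal}
There is a compact nonpositively curved square complex whose fundamental group $G$ contains rank-one elements $g_1,g_2,\dots$ with the following property. In every acylindrical action of $G$ on a hyperbolic space, all but finitely many $g_n$ are elliptic.
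\end{introthm}

Abbott showed that Dunwoody's inaccessible group has no universal acylindrical action, and left open whether there is a finitely presented example \cite{Abbott}. Behrstock--Hagen--Sisto asked whether all cocompactly cubulated groups are hierarchically hyperbolic \cite[Question~A]{BHS}. Theorem~\ref{ithm:no_universal} answers both questions.

\begin{introcor}\label{icor:not_hhg}
There is a finitely presented, torsion-free, cocompactly cubulated group that has no universal acylindrical action and no largest acylindrical action. It does not act acylindrically on its curtain model, and it is not a hierarchically hyperbolic group.
\end{introcor}

Our example owes a great deal to \cite{Shepherd}. Shepherd used an anti-torus to build a cubulated group $\Lambda$ whose action on the contact graph is not acylindrical, and our $g_n$ are essentially the elements he uses. He also proposed attacking the question from \cite{BHS} through largest acylindrical actions, but proved that $\Lambda$ has one. What we add is the observation that the first $n$ powers of $g_n$ lie in a product of two subgroups that do not depend on $n$. One further HNN extension forces both subgroups to be elliptic in every acylindrical action, whilst keeping the $g_n$ rank-one.

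\subsection{Constructing {\texorpdfstring{$Q$}{Q}}}

We sort the axes of loxodromic elements of $Z$ into families $\A_1,\A_2,\dots$, in such a way that two axes from the same family have bounded overlap. A \emph{barrier} is a geodesic that follows an axis from $\A_n$ for a suitable length $K_n$. The graph $Q$ is obtained by coning off every geodesic that contains no barrier. Cone-offs of this general kind are also used in \cite{Bal,Zbinden}.

The difficulty is the bottleneck property. Axes from different families can overlap for arbitrarily long, so the projection axioms of \cite{BBF} are not available. Instead, we show that if a path in $Z$ goes around a point $o$, then some point of the path is joined to $o$ by a geodesic with no barrier. That geodesic is found by repeatedly choosing between two subpaths, and each choice is used to steer away from one axis. The argument is modelled on the games of Schmidt and McMullen \cite{Schmidt,McMullen}. In particular, the device of serving the $n^{\mathrm{th}}$ family along an arithmetic progression of difference $2^n$ is Schmidt's.

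\subsection{Further directions}

The curtain model of a CAT(0) group recognises all of its stable subgroups \cite{PSZ}. A quasitree cannot do this, because a closed surface group has no quasiisometric embedding in a tree. We do not know whether every CAT(0) group acts on a single quasitree in which all \emph{virtually free} stable subgroups embed quasiisometrically.

Theorem~\ref{ithm:general} starts from one hyperbolic space. We do not know whether every countable group has an action on a hyperbolic space in which all of its generalised loxodromics are WPD loxodromics. If it does, then it has such an action on a quasitree.

\subsection*{Summary of proof locations}

Theorem~\ref{ithm:cat0} is proved in Section~\ref{subsec:cat0}. Theorem~\ref{ithm:general} is Theorems~\ref{thm:quasitree}, \ref{thm:wpd}, and~\ref{thm:acylindrical}. Theorem~\ref{ithm:no_universal} is Propositions~\ref{prop:rank_one} and~\ref{prop:elliptic}. Corollary~\ref{icor:not_hhg} is proved at the end of Section~\ref{sec:example}, which can be read independently of Sections~\ref{sec:quasitree} and~\ref{sec:properness}.

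\section{Axes in hyperbolic spaces}\label{sec:axes}

In this section we fix conventions and bound the overlap between axes. We write $\Nb_r(A)$ for the closed $r$--neighbourhood of a set $A$, and $(x|y)_o=\frac12(\dist(o,x)+\dist(o,y)-\dist(x,y))$ for the Gromov product. An isometry $g$ is \emph{loxodromic} if its stable translation length $\tau(g)=\lim_{j\to\infty}\frac1j\dist(x,g^jx)$ is positive, and \emph{elliptic} if it has bounded orbits.

\begin{definition}[Acylindricity, WPD]
For a group $G$ acting on a metric space, let $S_\eps(x,y)$ be the set of elements of $G$ that move both $x$ and $y$ by at most $\eps$. The action is \emph{non-uniformly acylindrical} if for each $\eps$ there exists $R$ such that $S_\eps(x,y)$ is finite whenever $\dist(x,y)\ge R$. It is \emph{acylindrical} if, moreover, the cardinality of these sets is bounded in terms of $\eps$. A loxodromic $g$ is \emph{WPD} if, for some (equivalently, every) point $x$ and each $\eps$, there exists $j>0$ such that $S_\eps(x,g^jx)$ is finite.
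\end{definition}

\noindent Every loxodromic of a non-uniformly acylindrical action is WPD.

\subsection{Conventions}\label{subsec:conventions}

Until the end of Section~\ref{sec:properness}, $G$ is a group acting on a geodesic space $(Z,\dist)$ whose triangles are $\delta$--thin for some $\delta>0$. This means that if $\alpha$ and $\beta$ are geodesics from $o$ to $x$ and $y$, then $\dist(\alpha(t),\beta(t))\le\delta$ for all $t\le(x|y)_o$. It implies that
\begin{equation}\label{eq:four}
(x|z)_o\ \ge\ \min\{(x|y)_o,(y|z)_o\}-\delta\qquad\text{for all }o,x,y,z\in Z.
\end{equation}

A \emph{line} for a loxodromic $g$ is a map $\ell:\R\to Z$, going from the repelling to the attracting fixed point of $g$ in $\partial Z$, such that $\dist(\ell(s),\ell(t))$ differs from $|s-t|$ by at most $20\delta$ for all $s,t$. Lines always exist \cite[Rem.~2.16]{KB}. The following standard facts hold when the constants $\frac1{10}$ and $\frac12$ are replaced by universal multiples of $\delta$; see \cite{CDP}, for instance. We rescale the metric so that $\delta\le\frac1{200}$ and they hold as written. Here $\ell$ is any line for the loxodromic $g$.
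\begin{enumerate}[label=(H\arabic*)]
\item Any two lines for $g$ are at Hausdorff distance at most $\frac1{10}$.\label{H:hausdorff}
\item If $s\le t$ and $\alpha$ is a geodesic from $\ell(s)$ to $\ell(t)$, then $\dist(\alpha(u),\ell(s+u))\le\frac1{10}$ for all $u$.\label{H:geodesic}
\item $\dist\big(g^i\ell(s),\ell(s+i\tau(g))\big)\le\frac1{10}$ for all $i\in\Z$ and $s\in\R$.\label{H:translate}
\item Every isometry $h$ satisfies $\tau(h)\ge\dist(z,h^2z)-\dist(z,hz)-\frac1{10}$ for all $z\in Z$.\label{H:criterion}
\item If $\tau(g)\ge\frac12$, then $\dist(z,gz)\ge\tau(g)+2\dist(z,\ell)-\frac1{10}$ for all $z\in Z$.\label{H:displacement}
\end{enumerate}

\begin{definition}[Axis]
The \emph{axis} $A_g$ of a loxodromic $g$ is the union of the closed $1$--neighbourhoods of all lines for $g$.
\end{definition}

The axis depends only on the unordered pair of fixed points of $g$, and $kA_g=A_{kgk^{-1}}$. We fix one line $\ell_g$ for each loxodromic $g$. By \ref{H:hausdorff}, we have $\Nb_1(\ell_g)\subset A_g\subset\Nb_{11/10}(\ell_g)$.

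\subsection{Overlaps}

Say that a loxodromic $g$ is \emph{$(R,N)$--WPD} if, for each $s\in\R$, at most $N$ elements of $G$ move every point of $\ell_g[s,s+R]$ by at most $100$.

If the action is acylindrical, then there is one pair $(R,N)$ that works for all loxodromics. If $g$ is merely WPD, then it is $(R,N)$--WPD for some pair depending on $g$. Indeed, let $x=\ell_g(0)$, choose $j$ so that $N=|S_{101}(x,g^jx)|$ is finite, and let $R=(j+1)\tau(g)$. Each interval $[s,s+R]$ contains $i\tau(g)$ and $(i+j)\tau(g)$ for some $i\in\Z$. By \ref{H:translate}, the elements to be counted lie in $g^iS_{101}(x,g^jx)g^{-i}$.

The next lemma is a version of a well-known commutator argument; compare \cite{BF02}.

\begin{lemma}[Bounded overlap]\label{lem:overlap}
Let $g,h\in G$ be loxodromic with $\tau(g),\tau(h)\le\tau$, and suppose that $g$ is $(R,N)$--WPD. If $A_g\ne A_h$, then
\[
\diam\big(A_g\cap\Nb_1(A_h)\big)\ <\ R+(N+1)\tau+10.
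\]
\end{lemma}

\begin{proof}
If the inequality fails, then there are $s,s'$ with $s'-s\ge R+(N+1)\tau$ such that $\ell_g(s)$ and $\ell_g(s')$ are within $5$ of points $\ell_h(u)$ and $\ell_h(u')$. After inverting $h$ and reparametrising $\ell_h$ if necessary, we may assume that $s=u\le u'$. Let $v\in[s,s']$. By \ref{H:geodesic} and thinness of quadrilaterals, $\ell_g(v)$ is within $6$ of some $\ell_h(v')$ with $v'\ge s$. Comparing distances to $\ell_g(s)$ and $\ell_h(s)$ gives $|v-v'|\le12$, so $\dist(\ell_g(v),\ell_h(v))\le20$.

By \ref{H:translate}, it follows that $h^{\pm1}$ sends $\ell_g(v)$ to within $41$ of $\ell_g(v\pm\tau(h))$, provided that both parameters lie in $[s,s']$. Therefore, for each $i\in\{0,\dots,N\}$, the commutator $g^{-i}h^{-1}g^ih$ moves every point of $\ell_g[s,s+R]$ by at most $100$. Two of these $N+1$ commutators must coincide, so $h$ commutes with a nontrivial power of $g$. Hence $g$ and $h$ have the same fixed points in $\partial Z$, and $A_g=A_h$.
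\end{proof}

\section{Barriers and the quasitree}\label{sec:quasitree}

In this section we associate a graph $Q$ to the following data. We show that $Q$ is a quasitree in which all of the given axes survive.

\begin{definition}[Axis system]
An \emph{axis system} is a sequence $(\A_n)_{n\ge1}$ of $G$--invariant sets of axes, together with numbers $\theta_n\ge10$, such that $\diam(A\cap\Nb_1(B))<\theta_n$ whenever $A$ and $B$ are distinct elements of the same $\A_n$.
\end{definition}

Nothing is assumed about overlaps between different families. Fix an axis system, and set
\[
K_n\ =\ \theta_n+10\cdot2^n+11.
\]

\begin{definition}[Barrier, the graph $Q$]
A \emph{barrier} is a geodesic that, for some $n$, has length $K_n$ and is contained in an element of $\A_n$. A geodesic is \emph{clear} if none of its subsegments is a barrier. Let $Q$ be the graph with vertex set $Z$ in which two distinct points are adjacent if they are joined by a clear geodesic. We write $\rho$ for the graph metric on $Q$.
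\end{definition}

The group $G$ acts on $Q$. Subsegments of clear geodesics are clear, and so are all geodesics of length at most one. Hence
\begin{equation}\label{eq:lipschitz}
\rho(x,y)\ \le\ \lceil\dist(x,y)\rceil\qquad\text{for all }x,y\in Z.
\end{equation}
In particular, $Q$ is connected, and every loxodromic of $Q$ is loxodromic on $Z$.

\subsection{Axes survive}

\begin{lemma}\label{lem:lower_bound}
If $\alpha$ is a geodesic from $x$ to $y$ with $\Nb_{2\delta}(\alpha)\subset A$ for some $A\in\A_n$, then $\dist(x,y)\le(K_n+1)\rho(x,y)$.
\end{lemma}

\begin{proof}
Let $L=\dist(x,y)$ and $\phi(z)=(y|z)_x=L-(x|z)_y$, so that $\phi(x)=0$ and $\phi(y)=L$. It suffices to show that $\phi(q)-\phi(p)\le K_n+1$ whenever there is a clear geodesic $\beta$ from $p$ to $q$. Suppose not. Then $(x|p)_y>(x|q)_y+\delta$, so \eqref{eq:four} gives $(p|q)_y\le(x|q)_y+\delta$. Thus every $s\in[\phi(p),\phi(q)-\delta]$ satisfies
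\[
(p|q)_y\ \le\ L-s\ \le\ (x|p)_y.
\]
By the second inequality, $\alpha(s)$ is $\delta$--close to the point at distance $L-s$ from $y$ on a geodesic $[y,p]$. By the first, that point is $\delta$--close to $\beta(\dist(p,y)-L+s)$. So $\beta$ has a subsegment of length $\phi(q)-\phi(p)-\delta>K_n$ inside $\Nb_{2\delta}(\alpha)\subset A$, contradicting the fact that it is clear.
\end{proof}

\begin{corollary}\label{cor:loxodromic}
If $g$ is loxodromic on $Z$ and $A_g\in\A_n$ for some $n$, then $g$ is loxodromic on $Q$.
\end{corollary}

\begin{proof}
Let $x=\ell_g(0)$ and $y=\ell_g(j\tau(g))$, where $j>0$. By \ref{H:geodesic}, Lemma~\ref{lem:lower_bound} applies to any geodesic from $x$ to $y$. Since $\rho(y,g^jx)\le1$ by \ref{H:translate}, we get $\rho(x,g^jx)\ge\frac{j\tau(g)-1}{K_n+1}-1$.
\end{proof}

\subsection{The bottleneck property}

The following proposition is the heart of the construction.

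\begin{proposition}[Clear line of sight]\label{prop:sight}
Let $\gamma$ be a continuous path in $Z$, and let $o$ lie on a geodesic between the endpoints of $\gamma$. There is a point $z$ of $\gamma$ such that every geodesic from $o$ to $z$ is clear.
\end{proposition}

\begin{proof}
All Gromov products in this proof are based at $o$. Say that a path from $x$ to $y$ has \emph{level} $t$ if $(x|y)=t$ and $(x|z)\ge t$ for all its points $z$. The path $\gamma_0=\gamma$ has level $0$. We shall construct nested subpaths $\gamma_0\supset\gamma_1\supset\cdots$, possibly reversing orientations, such that $\gamma_k$ has level $10k$.

Suppose that we have $\gamma_k$, going from $x$ to $y$, and write $t=10k$. If $\gamma_k$ has a point at distance at most $t+10$ from $o$, then we stop. Otherwise, both $(x|x)$ and $(y|y)$ are greater than $t+10$, whereas $(x|y)=t$. Let $\gamma'$ be the subpath of $\gamma_k$ that starts at $x$ and ends at the first point $z$ with $(x|z)=t+10$. Define $\gamma''$ in the same way, starting at $y$ and travelling backwards. Both have level $t+10$, and $\gamma_{k+1}$ will be one of them.

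We record two consequences of \eqref{eq:four}. Firstly, any two points of $\gamma_k$ have Gromov product at least $t-\delta$. So if $\alpha'$ and $\alpha''$ are geodesics from $o$ to points of $\gamma_k$, then
\begin{equation}\label{eq:together}
\dist(\alpha'(s),\alpha''(s))\le3\delta\qquad\text{for all }s\le t.
\end{equation}
Secondly, if $z'\in\gamma'$ and $z''\in\gamma''$, then $t=(x|y)\ge\min\{t+10,(z'|z'')\}-2\delta$, and so
\begin{equation}\label{eq:apart}
(z'|z'')\le t+2\delta.
\end{equation}

If $k=0$, then let $\gamma_1=\gamma'$. Otherwise, let $n=n(k)$ be the unique positive integer with $k\equiv2^{n-1}\pmod{2^n}$. Call an axis $A\in\A_n$ \emph{active} if $t\ge\theta_n$ and there is a geodesic $\alpha$ from $o$ to a point of $\gamma_k$ with $\alpha[t-\theta_n,t]\subset A$. If $A$ and $B$ are both active, then $\diam(A\cap\Nb_1(B))\ge\theta_n$ by \eqref{eq:together}, so $A=B$. If no axis is active, then let $\gamma_{k+1}=\gamma'$. If $A$ is active, then we choose $\gamma_{k+1}\in\{\gamma',\gamma''\}$ so that
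\begin{equation}\label{eq:avoid}
\text{no geodesic $\alpha$ from $o$ to a point of $\gamma_{k+1}$ has }\alpha[t-10,t+10]\subset A.
\end{equation}

Let us check that this is possible. If not, then there are geodesics $\alpha'$ and $\alpha''$, from $o$ to points $z'\in\gamma'$ and $z''\in\gamma''$, such that $A$ contains
\[
p_1=\alpha'(t-10),\qquad p_2=\alpha'(t+10),\qquad p_3=\alpha''(t+10).
\]
By \eqref{eq:together}, the pairwise distances between these points are at most $20+3\delta$. They are also at least $20-4\delta$. For the pairs involving $p_1$ this is seen by comparing distances to $o$, and for the remaining pair it holds because $(p_2|p_3)\le(z'|z'')\le t+2\delta$ by \eqref{eq:apart}. Each $p_i$ is within $2$ of a point $\ell(s_i)$ of a fixed line in $A$, so all three numbers $|s_i-s_j|$ lie in $[15,25]$. This is impossible, as one of them is the sum of the other two.

Every point of $\gamma_k$ is at distance at least $10k$ from $o$, and $\gamma$ is bounded. The process therefore stops at some stage $m$, with a point $z\in\gamma_m$ such that $\dist(o,z)\le10m+10$. Suppose that some geodesic $\alpha$ from $o$ to $z$ is not clear, say $\alpha[r,r+K_n]\subset A\in\A_n$. The integers $k$ with $n(k)=n$ form an arithmetic progression of difference $2^n$, so one of them satisfies
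\[
r+\theta_n\ \le\ 10k\ \le\ r+\theta_n+10\cdot2^n.
\]
We have $10k+10<r+K_n\le10m+10$, so $k<m$ and $z\in\gamma_{k+1}\subset\gamma_k$. Moreover, $A$ contains $\alpha[10k-\theta_n,10k+10]$. This shows that $A$ was active at stage $k$, and then it contradicts \eqref{eq:avoid}, because $\theta_n\ge10$.
\end{proof}

\begin{theorem}\label{thm:quasitree}
The graph $Q$ is a $6$--quasitree. Moreover, if $o$ lies on a geodesic of $Z$ from $x$ to $y$, then
\begin{equation}\label{eq:aligned}
\rho(x,o)+\rho(o,y)\ \le\ \rho(x,y)+3.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $x\ne y$. Let $x=x_0,\dots,x_m=y$ be an edge path in $Q$. Replacing each edge by a clear geodesic gives a continuous path in $Z$. The point $z$ provided by Proposition~\ref{prop:sight} lies on a clear geodesic from some $x_i$ to $x_{i+1}$, so both $x_i$ and $x_{i+1}$ are within $\rho$--distance $2$ of $o$. Taking the edge path to be a geodesic of $Q$ gives \eqref{eq:aligned}.

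Now let $w$ be a vertex on a geodesic $c$ of $Q$ from $x$ to $y$, and let $\alpha$ be a geodesic of $Z$ with the same endpoints. By \eqref{eq:lipschitz}, the function $\rho(x,\cdot)$ takes on $\alpha$ every integer value between $0$ and $\rho(x,y)$. Choose $o\in\alpha$ with $\rho(x,o)=\rho(x,w)$. By the previous paragraph, $c$ has a vertex $w'$ with $\rho(o,w')\le2$. Comparing distances to $x$ gives $\rho(w,w')\le2$, so $\rho(o,w)\le4$. Every edge path from $x$ to $y$ comes within $2$ of $o$, and hence within $6$ of $w$.
\end{proof}

\section{Weak properness of the action}\label{sec:properness}

We now show that the properness properties of the action on $Z$ pass to $Q$. We write $S^Q_\eps(x,y)$ for the set $S_\eps(x,y)$ defined using $\rho$. Since vertices are coarsely dense in $Q$, it is enough to consider pairs of vertices.

\subsection{Shifts}

An element of $S^Q_\eps(x,y)$ may move $x$ and $y$ a long way in $Z$. The next lemma says that it nevertheless acts like a translation on the middle of a geodesic from $x$ to $y$.

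\begin{lemma}[Shifts]\label{lem:shifts}
Let $\eps\ge0$, let $E\ge\eps+10$ be an integer, and let $\alpha$ be a geodesic of $Z$ from $x$ to $y$, where $\rho(x,y)\ge4E$. There are a subsegment $\alpha[u,v]$ and real numbers $\sigma_k$, for $k\in S^Q_\eps(x,y)$, such that:
\begin{enumerate}
\item $v-u\ge E$, and the $\rho$--diameter of $\alpha[u,v]$ is at most $3E$;\label{item:size}
\item $\dist(k\alpha(s),\alpha(s+\sigma_k))\le2\delta$ for all $s\in[u,v]$;\label{item:shift}
\item the $\sigma_k$ all lie in one interval of length $v-u$.\label{item:range}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(s)=\rho(x,\alpha(s))$. By \eqref{eq:aligned}, whenever $s\le s'$ we have
\begin{equation}\label{eq:monotone}
0\ \le\ \rho(\alpha(s),\alpha(s'))\ \le\ f(s')-f(s)+3.
\end{equation}
Choose $u,m,v$ with $f(u)=E$, $f(m)=2E$, and $f(v)=3E$. By \eqref{eq:monotone} we have $u<m<v$, and $E-3\le f\le3E+3$ on $[u,v]$. So $\alpha[u,v]$ has $\rho$--diameter at most $2E+9\le3E$, and its points are at $\rho$--distance at least $E-3$ from both $x$ and $y$. Also, $v-u\ge2E-1$ by \eqref{eq:lipschitz}. This proves \eqref{item:size}.

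Given $k\in S^Q_\eps(x,y)$, set $\sigma_k=\dist(x,y)-\dist(kx,y)$. Let $s\in[u,v]$. By \eqref{eq:aligned}, any geodesic $[x,kx]$ of $Z$ stays within $\rho$--distance $\eps+3$ of $kx$. Since $\rho(k\alpha(s),kx)\ge E-3>\eps+4$, the point $k\alpha(s)$ is at $\dist$--distance more than $1$ from $[x,kx]$. The same goes for $[y,ky]$. By thinness of the triangle with vertices $kx,ky,y$, the point $k\alpha(s)$ is therefore $\delta$--close to the point of $[kx,y]$ at distance $s$ from $kx$. By thinness of the triangle with vertices $kx,y,x$, the latter point is $\delta$--close to the point of $\alpha$ at distance $\dist(kx,y)-s$ from $y$, which is $\alpha(s+\sigma_k)$. This proves \eqref{item:shift}.

Finally, $\rho(kx,k\alpha(m))=2E$, so \eqref{item:shift} gives $|f(m+\sigma_k)-2E|\le\eps+1\le E-9$. By \eqref{eq:monotone}, this forces $m+\sigma_k\in[u,v]$, which proves \eqref{item:range}.
\end{proof}

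\begin{corollary}\label{cor:count}
In the setting of Lemma~\ref{lem:shifts}, suppose that at most $N$ elements of $G$ move every point of $\alpha[u,v]$ by $\dist$--distance at most $2$. Then each interval of length one contains $\sigma_k$ for at most $N$ elements $k$. In particular, $S^Q_\eps(x,y)$ is finite.
\end{corollary}

\begin{proof}
If $|\sigma_k-\sigma_{k'}|\le1$, then $k'^{-1}k$ moves every point of $\alpha[u,v]$ by at most $1+4\delta$.
\end{proof}

\subsection{WPD elements}

\begin{theorem}\label{thm:wpd}
If $G$ is countable, then there is an axis system for which every WPD loxodromic of $Z$ is a WPD loxodromic of $Q$. If the action on $Z$ is non-uniformly acylindrical, then so is the action on $Q$.
\end{theorem}

\begin{proof}
Let $h_1,h_2,\dots$ be the WPD loxodromics of $Z$, and let $\A_n=\{kA_{h_n}:k\in G\}$. (If there are none, let every $\A_n$ be empty.) Lemma~\ref{lem:overlap}, applied to $h_n$ and its conjugates, provides a number $\theta_n$ for each $n$ that makes this an axis system.

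Let $g=h_n$, and say that $g$ is $(R,N)$--WPD. It is loxodromic on $Q$ by Corollary~\ref{cor:loxodromic}. Given $\eps$, choose an integer $E\ge\max\{\eps+12,R\}$. Let $x=\ell_g(0)$ and $y=\ell_g(j\tau(g))$, where $j$ is large enough that $\rho(x,y)\ge4E$. Apply Lemma~\ref{lem:shifts}, with $\eps+2$ in place of $\eps$, to a geodesic $\alpha$ from $x$ to $y$. By \ref{H:geodesic}, an element that moves every point of $\alpha[u,v]$ by at most $2$ moves every point of $\ell_g[u,v]$ by at most $3$. As $v-u\ge R$, there are at most $N$ such elements, so $S^Q_{\eps+2}(x,y)$ is finite by Corollary~\ref{cor:count}. This set contains $S^Q_\eps(x,g^jx)$, because $\rho(y,g^jx)\le1$. Thus $g$ is WPD on $Q$.

Now suppose that the action on $Z$ is non-uniformly acylindrical, and let $R$ be such that $S_2(p,q)$ is finite whenever $\dist(p,q)\ge R$. Given $\eps$, choose an integer $E\ge\max\{\eps+10,R\}$. Corollary~\ref{cor:count} shows that $S^Q_\eps(x,y)$ is finite whenever $\rho(x,y)\ge4E$.
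\end{proof}

\subsection{Acylindrical actions}

The bound obtained from Corollary~\ref{cor:count} grows with $v-u$, which $\rho$ does not control. To get a uniform bound, we arrange for $K_n$ to be comparable to the translation lengths occurring in $\A_n$. Two nearby shifts then produce so many barriers that $\alpha[u,v]$ would have to be long in $Q$.

\begin{theorem}\label{thm:acylindrical}
If the action of $G$ on $Z$ is acylindrical, then there is an axis system for which the action on $Q$ is acylindrical and has the same loxodromic elements.
\end{theorem}

\begin{proof}
Choose $R$ and $N$ so that $|S_{100}(p,q)|\le N$ whenever $\dist(p,q)\ge R-1$. Every loxodromic of $Z$ is then $(R,N)$--WPD. By Lemma~\ref{lem:overlap}, we obtain an axis system by setting
\[
\A_n=\{A_g\,:\,0<\tau(g)\le2^n\},\qquad\theta_n=R+(N+1)2^n+10.
\]
There is an integer $C$ such that $K_n+1\le2^nC$ for all $n$. The two actions have the same loxodromics by \eqref{eq:lipschitz} and Corollary~\ref{cor:loxodromic}.

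Given $\eps$, choose an integer $E\ge\max\{\eps+10,R\}$, and suppose that $\rho(x,y)\ge4E$. Let $\alpha[u,v]$ and $(\sigma_k)$ be as in Lemma~\ref{lem:shifts}, and write $w=v-u$. We claim that if $k,k'\in S^Q_\eps(x,y)$ are such that $\sigma=\sigma_k-\sigma_{k'}$ lies in $[1,\frac w2]$, then
\begin{equation}\label{eq:gap}
\sigma\ \ge\ \frac{w}{24CE}.
\end{equation}

Let $h=k'^{-1}k$. For $s\in[u,v-\sigma]$, both $k\alpha(s)$ and $k'\alpha(s+\sigma)$ are $2\delta$--close to $\alpha(s+\sigma_k)$, so
\[
\dist(h\alpha(s),\alpha(s+\sigma))\le4\delta.
\]
In particular, $h$ moves every point of $\alpha[u,v-\sigma]$ by at most $\sigma+4\delta$, and $h^2$ moves $\alpha(u)$ by at least $2\sigma-8\delta$. It follows from \ref{H:criterion} that $h$ is loxodromic, with $\sigma-\frac14\le\tau(h)\le2\sigma$. Now \ref{H:displacement} shows that $\alpha[u,v-\sigma]$ lies in $\Nb_{1/2}(\ell_h)$, so its $2\delta$--neighbourhood is contained in $A_h$. Choose $n$ with $2\sigma\le2^n\le4\sigma$. Then $A_h\in\A_n$, and Lemma~\ref{lem:lower_bound} gives
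\[
\frac w2\ \le\ w-\sigma\ \le\ (K_n+1)\,\rho(\alpha(u),\alpha(v-\sigma))\ \le\ 4C\sigma\cdot3E.
\]
This proves \eqref{eq:gap}.

The $\sigma_k$ lie in an interval of length $w$, which we cut into $24CE+1$ pieces of equal length. By the claim, two shifts in the same piece differ by less than one. Since $w\ge R$, Corollary~\ref{cor:count} shows that each piece accounts for at most $N$ elements. Hence $|S^Q_\eps(x,y)|\le(24CE+1)N$, a bound that does not depend on $x$ and $y$.
\end{proof}

\subsection{CAT(0) spaces}\label{subsec:cat0}

The definition of the curtain model involves a choice of weights, which we fix once and for all. We need the following facts about it.

\begin{theorem}[{\cite[\S4, \S9, and Appendix]{PSZ}}]\label{thm:PSZ}
There are constants $\delta_0$ and $q$ such that every CAT(0) space $(X,\dist_X)$ has an $\isom X$--invariant metric $\Dist\le q(1+\dist_X)$ for which $\X=(X,\Dist)$ has the following properties.
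\begin{enumerate}
\item $\X$ is $\delta_0$--hyperbolic, and is coarsely dense in its injective hull.
\item If $z$ lies on the CAT(0) geodesic from $x$ to $y$, then $\Dist(x,z)+\Dist(z,y)\le\Dist(x,y)+q$.
\item A semisimple isometry of $X$ is contracting if and only if it is loxodromic on $\X$.
\item Every group acting properly on $X$ acts non-uniformly acylindrically on $\X$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{ithm:cat0}]
Let $Z$ be the injective hull of $\X$. It is a geodesic $\delta_0$--hyperbolic space to which the action of $G$ extends \cite[Props~1.3 and~3.7]{Lang}. After rescaling by a universal factor, it satisfies the conventions of Section~\ref{subsec:conventions}. As $\X$ is coarsely dense in $Z$, the action on $Z$ is non-uniformly acylindrical, and so all of its loxodromics are WPD.

The group $G$ is countable, because only finitely many of its elements move a basepoint of $X$ by at most a given amount. Let $Q$ be given by Theorem~\ref{thm:wpd}. It is a $6$--quasitree by Theorem~\ref{thm:quasitree}, the action on it is non-uniformly acylindrical, and it has the same loxodromics as $\X$. The map $X\to Z\to Q$ is equivariant and uniformly coarsely Lipschitz. This proves the first two items.

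Finally, let $z$ lie on the CAT(0) geodesic from $x$ to $y$. By Theorem~\ref{thm:PSZ}, the Gromov product $(x|y)_z$ in $Z$ is uniformly bounded, so $z$ is uniformly close to a geodesic of $Z$ from $x$ to $y$. By \eqref{eq:lipschitz} and \eqref{eq:aligned}, the quantity $\rho(x,z)+\rho(z,y)-\rho(x,y)$ is uniformly bounded. The image of a CAT(0) geodesic is uniformly coarsely connected, so it is an unparametrised rough geodesic of $Q$.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
The quasitree in Theorem~\ref{ithm:cat0} cannot be replaced by a tree. The $(2,3,7)$ triangle group acts geometrically on $\mathbf H^2$, so its elements of infinite order are contracting, but it has no unbounded orbit in any tree \cite{Serre}.

Nor can properness be dropped. Suppose that $\pi:\mathbf H^2\to Q$ is coarsely Lipschitz and $\isom\mathbf H^2$--equivariant. The distance between $\pi x$ and $\pi y$ is then a function of the distance between $x$ and $y$. If some element is loxodromic on $Q$, then this function grows linearly, so $\pi$ is a quasiisometric embedding and $Q$ is not a quasitree.
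\end{remark}

\section{A cubulated group with no universal acylindrical action}\label{sec:example}

In this section we prove Theorem~\ref{ithm:no_universal}. The starting point is an \emph{anti-torus}, as constructed by Wise \cite{Wise} and Janzen--Wise \cite{JW}.

\begin{theorem}[{\cite{JW}}]\label{thm:antitorus}
There is a compact square complex $Y$ with one vertex that has the following properties. Its universal cover is a product $T_h\times T_v$ of two locally finite trees, and $\Gamma=\pi_1Y$ preserves the factors. Moreover, there are nontrivial cyclically reduced words $a$ in the vertical edges and $b$ in the horizontal edges such that no nontrivial power of $a$ commutes with a nontrivial power of $b$.
\end{theorem}

Let $(o_h,o)$ be the base vertex of $T_h\times T_v$. The subgroup $H\le\Gamma$ generated by the horizontal edges is the stabiliser of $o\in T_v$. The element $a$ fixes $o_h$, and translates by its word length $|a|$ along a line $L\subset T_v$ through $o$.

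\subsection{The group}

Following Shepherd \cite{Shepherd}, let $Y_1$ be obtained from $Y$ by attaching both boundary circles of an annulus along the loop $a$, with matching orientations. The annulus is made of $|a|$ squares, and we write $t$ for its transverse edge at the start of the word $a$. Let $P\subset Y_1$ be the rose consisting of $t$ and the horizontal edges of $Y$. Let $Y_2$ be obtained by gluing $P\times S^1$ to $Y_1$ along $P$, where $S^1$ is a single edge $s$. The fundamental groups of $Y_1$ and $Y_2$ are
\[
\Lambda=\langle\Gamma,t\mid[t,a]\rangle\qquad\text{and}\qquad G=\langle\Lambda,s\mid[s,k]\text{ for }k\in K\rangle,\qquad\text{where }K=\langle H,t\rangle.
\]

Declare the transverse edges of the annulus to be horizontal and $s$ to be vertical. The sides of each square then alternate between horizontal and vertical, so the link of the vertex of $Y_2$ is bipartite. It has no double edges, because $a$ is cyclically reduced. Hence $Y_2$ is nonpositively curved, and $G$ is torsion-free. The subcomplexes $Y\subset Y_1\subset Y_2$ are locally convex, so we have convex inclusions of universal covers $T_h\times T_v\subset X_1\subset X$.

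Since $b$ fixes a vertex of the locally finite tree $T_v$, for each $n\ge1$ there exists $p_n\ge1$ such that $b^{p_n}$ fixes the vertices $o,ao,\dots,a^no$. Define
\[
g_n\ =\ a\,t\,b^{p_n}.
\]

\begin{lemma}\label{lem:powers}
If $0\le j\le n$, then $g_n^j\in a^jK$.
\end{lemma}

\begin{proof}
Suppose inductively that $g_n^j=a^jk$, where $k\in K$ and $j<n$. The element $a^{-j}b^{p_n}a^j$ fixes $o$, so it lies in $H$. As $t$ commutes with $a$, we have
\[
g_n^{j+1}\ =\ a\,t\,b^{p_n}a^jk\ =\ a^{j+1}\,t\,(a^{-j}b^{p_n}a^j)\,k\ \in\ a^{j+1}K.\qedhere
\]
\end{proof}

\subsection{The elements are rank-one}

Fix $n$, and write $g=g_n$ and $p=p_n$. The following is where the anti-torus is used; compare \cite[\S2]{Shepherd}.

\begin{lemma}\label{lem:segment}
The set $I=L\cap b^{-p}L$ is a bounded segment that is fixed pointwise by $b^p$.
\end{lemma}

\begin{proof}
The set $I$ is a subinterval of $L$ containing $o$ and $ao$. The element $b^p$ embeds it isometrically in $L$ and fixes those two points, so it fixes $I$ pointwise. If $I$ were unbounded, then $a^{-i}b^pa^i$ would fix $o$ for infinitely many $i$. These elements all move $o_h$ by the same distance, because $a$ fixes $o_h$. By properness of the action of $\Gamma$ on $T_h\times T_v$, two of them would coincide, and then $b^p$ would commute with a nontrivial power of $a$.
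\end{proof}

We use a criterion of Caprace--Sageev \cite[Lem.~6.2]{CS}. Suppose that an automorphism of a finite-dimensional CAT(0) cube complex maps a halfspace properly into itself, and that no hyperplane crosses both of the two bounding hyperplanes. Then the automorphism is contracting.

\begin{proposition}\label{prop:rank_one}
Every $g_n$ is a rank-one isometry of $X$.
\end{proposition}

\begin{proof}
Let $J$ be the hyperplane of $X$ dual to the edge from $1$ to $t$, and let $J_1=J\cap X_1$. The translates of $J$ are pairwise disjoint, so they are dual to a tree. The biinfinite edge path through $1$ that reads $atb^p$ periodically crosses the hyperplanes $g^iJ$ in order, each in the positive $t$--direction, and it crosses no other translate of $J$. Its image in the dual tree therefore has no backtracking. So $g$ maps a halfspace of $J$ properly into itself, and $g^iJ$ separates $J$ from $g^mJ$ whenever $0<i<m$. By the above criterion, it suffices to show that no hyperplane crosses both $J$ and $g^mJ$ when $m$ is large.

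Suppose that some hyperplane crosses both. It is dual to vertical edges, so one side of its carrier contains a horizontal edge path that crosses both $J$ and $g^mJ$. The retraction $Y_2\to Y_1$ that collapses $S^1$ lifts to a $\Lambda$--equivariant retraction $X\to X_1$. This sends horizontal edges to horizontal edges, and it sends edges dual to $J$ to edges dual to $J_1$. We thus obtain a horizontal edge path in $X_1$ that crosses $J_1$ and $g^mJ_1$, and hence crosses $g^iJ_1$ for all $i\in\{0,\dots,m\}$.

Let $T$ be the tree dual to the hyperplanes of $X_1$ that cut vertical edges. Its vertices are the components of the graph formed by the horizontal edges of $X_1$. By convexity of $T_h\times T_v$, the tree $T_v$ embeds $\Gamma$--equivariantly in $T$. The carrier of $J_1$ is a strip that projects onto $L\subset T$. The element $t$ maps one side of this strip to the other, taking each vertex to its horizontal neighbour, so $t$ fixes $L$ pointwise.

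Our horizontal path projects to a single vertex $v\in T$, and $v\in g^iL$ for all $i\in\{0,\dots,m\}$. Write $v_i=g^{-i}v\in L$. For $i\ge1$ we have $atb^pv_i=v_{i-1}\in L$. Since $at$ preserves $L$, this implies that $v_i\in I$. By Lemma~\ref{lem:segment}, $b^p$ fixes $v_i$, and hence $v_{i-1}=av_i$. So $I$ contains both $v_m$ and $v_1=a^{m-1}v_m$, and therefore $(m-1)|a|\le\diam I$. This bounds $m$.
\end{proof}

\subsection{The elements are eventually elliptic}

We need two facts about acylindrical actions on hyperbolic spaces. A subgroup that contains no loxodromic has bounded orbits \cite[Thm~1.1]{Osin}, and the centraliser of a loxodromic is virtually cyclic \cite[Lem.~6.5, Cor.~6.6]{DGO}.

\begin{proposition}\label{prop:elliptic}
In any acylindrical action of $G$ on a geodesic hyperbolic space $W$, the element $g_n$ is elliptic for all sufficiently large $n$.
\end{proposition}

\begin{proof}
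By normal forms in HNN extensions, $\langle a,t\rangle\cong\Z^2$, and $\langle k,s\rangle\cong\Z^2$ for every nontrivial $k\in K$. So neither $\langle a\rangle$ nor $K$ contains a loxodromic, and both have bounded orbits. Fix $w\in W$ and let $\eps=\diam(\langle a\rangle w)+\diam(Kw)$. Let $R$ and $N$ be such that $|S_\eps(x,y)|\le N$ whenever $\dist(x,y)\ge R$.

By Lemma~\ref{lem:powers}, the $n+1$ distinct elements $1,g_n,\dots,g_n^n$ all move $w$ by at most $\eps$. They commute with $g_n$, so they lie in $S_\eps(w,g_n^iw)$ for every $i$. If $n\ge N$, then it follows that $\dist(w,g_n^iw)<R$ for every $i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor:not_hhg}]
By Proposition~\ref{prop:rank_one} and Theorem~\ref{thm:PSZ}, every $g_n$ is a WPD loxodromic of the curtain model $\X$, and hence of its injective hull. According to \cite[Thm~1.4]{Osin}, each $g_n$ is therefore loxodromic in some cobounded acylindrical action of $G$ on a hyperbolic space. By Proposition~\ref{prop:elliptic}, no single acylindrical action makes all of them loxodromic. So $G$ has no universal acylindrical action, and its action on $\X$ is not acylindrical.

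A \emph{largest} acylindrical action is a cobounded acylindrical action on a hyperbolic space that dominates all others \cite{ABO}. Every $g_n$ would be loxodromic in such an action, so $G$ has none. Since every hierarchically hyperbolic group has a largest acylindrical action \cite[Thm~A]{ABD}, the group $G$ is not hierarchically hyperbolic.
\end{proof}

\end{document}
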